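\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,thm-restate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{A quantum speedup over gradient descent\\ for non-smooth convex optimization in moderate dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
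\maketitle

\begin{abstract}
We consider minimizing a convex $G$-Lipschitz function on a ball of radius $R$ in $\R^n$ to accuracy $\eps$, given black-box access to its values and subgradients. Gradient descent uses $O((GR/\eps)^2)$ queries, and this is classically optimal once $n\ge (GR/\eps)^2$. Garg, Kothari, Netrapalli, and Sherif proved that it is also optimal among quantum algorithms, but only from dimension $\tO((GR/\eps)^4)$ onward.

We show that a larger dimension is really needed, by giving a quantum algorithm that makes $O(n^{1/3}GR/\eps)$ queries. It outperforms every classical algorithm when $(GR/\eps)^{3/2}\ll n\ll (GR/\eps)^3$. For example, at $GR/\eps=\sqrt n$ it makes $O(n^{5/6})$ queries, while classical algorithms need $\Omega(n)$. We also strengthen the lower bound: it holds in dimension $O((GR/\eps)^4)$, with no logarithmic factors, even for exponentially small success probability. Thus the dimension at which quantum speedups over gradient descent end lies between $\Omega((GR/\eps)^3)$ and $O((GR/\eps)^4)$.
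\end{abstract}

\section{Introduction}

Gradient descent minimizes a Lipschitz convex function in a number of steps that does not depend on the dimension, and classically this number cannot be improved. Garg, Kothari, Netrapalli, and Sherif~\cite{GKNS21} asked whether a quantum computer can do better, and proved that it cannot when the dimension is large enough. Their hard functions need roughly the square of the dimension that suffices for the classical lower bound. This paper is about the dimensions in between, where it turns out that quantum computers can be polynomially faster.

\subsection{First-order convex optimization}

We work in the black-box model of~\cite{GKNS21}. An algorithm has an oracle for $f$ and an oracle that returns some subgradient of $f$. A quantum algorithm may query both in superposition.

\begin{problem}[First-order convex minimization]\label{prob:main}
Let $f:\R^n\to\R$ be convex and $G$-Lipschitz on the closed ball of radius $R$ around the origin, and let $f^*$ be its minimum on that ball. Given $n$, $G$, $R$, and $\eps\le GR$, output a point $x$ of the ball such that $f(x)\le f^*+\eps$ with probability at least $2/3$.
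\end{problem}

By rescaling, the query complexity depends only on $n$ and $GR/\eps$. Outside the statements of the first two theorems we take $G=R=1$, and we write $Q(n,\eps)$ for the quantum query complexity.

\subsection{Known bounds for first-order convex minimization}

The classical complexity is known up to a logarithmic factor. Projected subgradient descent makes $O(\eps^{-2})$ queries, and the center of gravity method makes $O(n\log(2/\eps))$ queries~\cite{NY83,Bub15}. Every randomized algorithm needs
\begin{equation}\label{eq:classical}
\Omega(\min\{n,\eps^{-2}\})
\end{equation}
queries. This follows from the randomized lower bound of~\cite{GKNS21} by adding unused coordinates or relaxing the accuracy.

Quantum speedups have been ruled out at both ends of the range. The main theorem of~\cite{GKNS21} gives $Q(n,\eps)=\Omega(\eps^{-2})$ for some $n=\tO(\eps^{-4})$. At the other end, Childs~\cite{Chi26} and Augustino et al.~\cite{ACF+26} recently proved lower bounds that are linear or nearly linear in $n$ at high accuracy.

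The strongest form one could hope for in the theorem of~\cite{GKNS21} is therefore that it holds already for $n=O(\eps^{-2})$. Then \eqref{eq:classical} would apply to quantum algorithms for all $n$ and $\eps$.

\subsection{Quantum algorithms for first-order convex minimization}

Our main result shows that this statement is false, by a polynomial factor.

\begin{restatable}[Quantum speedup]{theorem}{UB}\label{thm:ub}
There is a quantum algorithm that solves Problem~\ref{prob:main} using $O(n^{1/3}GR/\eps)$ queries. When $n\le (GR/\eps)^3$, it only queries the oracle for $f$.
\end{restatable}

This is smaller than the classical lower bound \eqref{eq:classical} whenever $\eps^{-3/2}\ll n\ll\eps^{-3}$. To our knowledge it is the first polynomial quantum speedup for Problem~\ref{prob:main} on the whole class of Lipschitz convex functions, against classical algorithms that are given subgradients. The theorem concerns queries only. We do not bound the number of other gates.

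The algorithm simulates a quantum particle that is pushed downhill by a moving barrier. Suppose the current point has error $\delta$. The particle starts in a wave packet of radius about $\delta$ around that point, so its momentum is $\kappa\approx n/\delta$. Its potential energy is $u=\exp((f-\mathrm{level})/\theta)$, a soft wall of thickness $\theta\approx\delta/M$, and we lower the level at constant speed. Convexity and the virial identity show that the particle keeps up with the wall if we lower it by $M\theta$ over a time $\kappa/M$.

The query cost of simulating this motion is governed by the time integral of $\E[u^2]$, which can be large if the particle hits the wall at high speed. So we measure $u$ weakly, and raise the level by $\theta$ whenever the detector clicks. This drains energy at a rate proportional to $u^2$, so a bound on the energy also bounds the cost. The measurement heats the particle as well, and this limits $M$ to about $(\kappa\delta)^{2/3}\approx n^{2/3}$. The resulting cost is $\kappa/M\approx n^{1/3}/\delta$.

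On the other side, we strengthen the lower bound of~\cite{GKNS21}. We remove the logarithmic factors from the dimension, and we reduce the success probability from inverse polynomial to exponentially small.

\begin{restatable}[Quantum lower bound]{theorem}{LB}\label{thm:lb}
There are constants $c,C>0$ with the following property. If $GR/\eps\ge C$ and $n\ge C(GR/\eps)^4$, there is a distribution over instances of Problem~\ref{prob:main} on which every quantum algorithm with at most $c(GR/\eps)^2$ queries finds an $\eps$-approximate minimum with probability at most $2^{-c(GR/\eps)^2}$.
\end{restatable}

Let $n_*(\eps)$ be the least dimension in which $Q(n,\eps)\ge c\eps^{-2}$. Theorems~\ref{thm:ub} and~\ref{thm:lb} give
\[
\Omega(\eps^{-3})\le n_*(\eps)\le O(\eps^{-4}),
\]
where the previous bounds were $\widetilde\Omega(\eps^{-2})$ and $\tO(\eps^{-4})$. We do not determine the exponent for general convex functions.

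For maxima of a moderate number of affine functions we can extend the speedup all the way to dimension $\eps^{-4}$.

\begin{restatable}[Maxima of affine functions]{theorem}{POLY}\label{thm:poly}
Fix a constant $C_0\ge1$. Let $f(x)=\max_{i\le k}(\ip{a_i}{x}+b_i)$ with $\norm{a_i}\le1$ and $f(0)-f^*\le C_0\eps$. If $\eps^{-2}\log(2k)\le n\le\eps^{-4}$, then Problem~\ref{prob:main} with $G=R=1$ can be solved using $O(n^{1/3}\eps^{-2/3})$ quantum queries to $f$.
\end{restatable}

The second open problem of~\cite{GKNS21} suggests that the functions $\max_i\ip{v_i}{x}$, with $\Theta(\eps^{-2})$ orthonormal vectors $v_i$, might give their lower bound in a smaller dimension. Theorems~\ref{thm:ub} and~\ref{thm:poly} show that these functions can be minimized with $o(\eps^{-2})$ queries whenever $n=o(\eps^{-4})$.

\subsection{Related work}

Chakrabarti et al.~\cite{CCLW20} and van Apeldoorn et al.~\cite{vAGGdW20} showed that quantum algorithms can compute subgradients from function values with little overhead. This speeds up optimization from values or membership queries, but does not beat classical algorithms that have subgradients. In that stronger model, \cite{GKNS21} obtained a quadratic speedup on one special family of functions.

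The $\Omega(n/\log n)$ lower bound of Childs~\cite{Chi26} is for accuracy of order $n^{-49}$. The $\Omega(n)$ bound of Augustino et al.~\cite{ACF+26} is for membership queries to ellipsoids with inner radius $\Theta(1/n)$, and they also treat ill-conditioned quadratics. Neither conflicts with Theorem~\ref{thm:ub}, which implies that an $\Omega(n)$ lower bound for Problem~\ref{prob:main} requires $\eps=O(n^{-2/3})$.

Optimizing by Schr\"odinger dynamics is the idea behind quantum Hamiltonian descent, introduced by Leng et al.~\cite{LHLW23}. Its convergence proof also combines convexity with the generator of dilations. For Lipschitz convex functions, Chakrabarti et al.~\cite{CHW+25} showed that it can be implemented with $\tO(n^{3/2}\eps^{-2})$ queries. The moving barrier and the measurement feedback are what allow us to go below the classical complexity.

We turn the dynamics into a query algorithm with the catalyst method of Belovs and Yolcu~\cite{BY23}, which was developed into the theory of transducers in~\cite{BJY24}. Catalysts based on the Cayley transform, like ours, underlie the recent query-optimal simulations of time-dependent Hamiltonians~\cite{CGWZ26a} and of Lindbladians~\cite{CGWZ26b,WY26}. We need a version whose cost depends on the state and not on the norm of the generator, so we prove it directly.

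Our lower bound builds on the function of Nemirovski~\cite{Nem94}, the wall function of Bubeck et al.~\cite{BJLLS19}, and their use against quantum algorithms in~\cite{GKNS21}. We use a different wall, and a weighted form of the hybrid argument. The paper~\cite{BJLLS19} also gives a classical algorithm with $\tO(n^{1/3}\eps^{-2/3})$ parallel rounds, but its total number of queries is subject to \eqref{eq:classical}.

\subsection{Paper organization and summary of contributions}

Section~\ref{sec:prelim} fixes the model and collects three tools. Section~\ref{sec:ub} constructs a quantum descent step and derives Theorems~\ref{thm:ub} and~\ref{thm:poly} from it. Section~\ref{sec:lb} proves Theorem~\ref{thm:lb}. Section~\ref{sec:open} lists what remains open.

\section{Preliminaries}\label{sec:prelim}

Let $B$ be the open unit ball of $\R^n$ and $\bar B$ its closure. Complex inner products are conjugate-linear in the first argument, logarithms are natural, and $\Delta$ is the Laplacian.

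As in~\cite{GKNS21}, an algorithm chooses a finite number of bits of precision, and a query XORs the rounded answer into a register. Operations that do not depend on $f$ are free. We let the workspace be a separable Hilbert space. This adds no power: at fixed precision there are finitely many oracles, so the states that an algorithm reaches span a finite-dimensional space, to which it can be restricted.

The first tool is due to Belovs and Yolcu~\cite{BY23}. We include its short proof.

\begin{lemma}[Catalysts]\label{lem:catalyst}
Let $\cH_{\rm in}$, $\cH_{\rm out}$, and $\cW$ be separable Hilbert spaces. For each index $a$, let $\sigma_a\in\cH_{\rm in}$ and $\tau_a\in\cH_{\rm out}$ be unit vectors, let $v_a\in\cW$, and let $O_a$ be a unitary on $\cW$. Suppose that for all $a,b$,
\begin{equation}\label{eq:gram}
\ip{\tau_a}{\tau_b}-\ip{\sigma_a}{\sigma_b}=\ip{O_av_a}{O_bv_b}-\ip{v_a}{v_b}.
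\end{equation}
Then for every $N$ there is an algorithm, independent of $a$, that makes $N$ controlled calls to $O_a$ and maps $\sigma_a$ to within distance $2\norm{v_a}/\sqrt N$ of $\tau_a$ tensored with a fixed state.
\end{lemma}

\begin{proof}
Let $\cH=\cH_{\rm in}\oplus\cH_{\rm out}\oplus\ell^2$. By \eqref{eq:gram}, the map $\sigma_a\oplus O_av_a\mapsto\tau_a\oplus v_a$ extends to an isometry between two closed subspaces of $\cH\oplus\cW$. Both have infinite-dimensional complements, so it extends to a unitary $S$.

Work in $\cH^{\oplus N}\oplus\cW$. For $j=1,\dots,N$, apply $O_a$ to $\cW$, and then apply $S$ to the sum of $\cW$ and the $j$th copy of $\cH$. This maps $N^{-1/2}(\sigma_a\oplus\dots\oplus\sigma_a\oplus v_a)$ to $N^{-1/2}(\tau_a\oplus\dots\oplus\tau_a\oplus v_a)$. Dropping $v_a$ from the input and from the output costs $\norm{v_a}/\sqrt N$ each time.
\end{proof}

The second tool is Rellich's identity~\cite{Rel40}, a consequence of the divergence theorem. Let $\cD=H^2(B)\cap H^1_0(B)$, the domain of the Dirichlet Laplacian. For $x^*\in\bar B$, put $Y=x-x^*$ and $D=Y\cdot\nabla+n/2$. Then for all $\psi\in\cD$,
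\begin{equation}\label{eq:rellich}
2\re\ip{D\psi}{\Delta\psi}=-2\norm{\nabla\psi}^2+\int_{\partial B}|\partial_\nu\psi|^2\,Y\cdot\nu\ \ge\ -2\norm{\nabla\psi}^2 .
\end{equation}
Here $\nu$ is the outer normal, and the inequality holds because $Y\cdot\nu=1-\ip{x^*}{x}\ge0$ on $\partial B$.

The third tool is concentration on the sphere~\cite[Lemma 2.2]{Bal97}. If $v$ is a uniformly random unit vector in $\R^m$ and $\norm x\le1$, then
\begin{equation}\label{eq:sphere}
\Pr(|\ip vx|\ge\rho)\le2e^{-m\rho^2/2}\qquad\text{for all }\rho>0.
\end{equation}

\section{Quantum speedup}\label{sec:ub}

Both upper bounds come from the following subroutine. It starts from a wave function supported in a sublevel set and finds a noticeably lower point.

\begin{proposition}[Descent step]\label{prop:step}
Given $0<\delta\le1$, $\kappa\ge10^4/\delta$, $\ell\in\R$, and a unit vector $\varphi\in L^2(B)$, there is a quantum algorithm that makes
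\[
O\bigl(\kappa^{1/3}\delta^{-2/3}+\kappa^{1/2}\bigr)
\]
queries to $f$, outputs a point $x\in B$, and has the following guarantee. Suppose that $f$ is convex and $1$-Lipschitz on $\bar B$, and that $f^*\le\ell-\delta$. Suppose also that some unit vector $\psi_0\in C_c^\infty(B)$ satisfies
\[
\norm{\psi_0-\varphi}\le\tfrac1{100},\qquad\norm{\nabla\psi_0}\le\kappa,\qquad f\le\ell\text{ on the support of }\psi_0.
\]
Then $f(x)\le\ell-\delta/250$ with probability at least $1/4$.
\end{proposition}

We first define an ideal continuous-time process, then show that it descends, and finally simulate it with few queries.

\subsection{The process and basic properties}

Set
\begin{equation}\label{eq:params}
M=\min\Bigl\{\Bigl(\frac{\kappa\delta}{53}\Bigr)^{2/3},\sqrt\kappa\Bigr\},\qquad T=\frac\kappa M,\qquad\gamma=\frac MT,\qquad\alpha=\frac M{\kappa^2},\qquad\theta=\frac\delta{53M}.
\end{equation}
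Here $T$ is the running time, $\theta$ is the thickness of the barrier, $\gamma$ is its speed in units of $\theta$, and $K=-\alpha\Delta$, with domain $\cD$, is the kinetic energy. The assumptions on $\kappa$ and $\delta$ give
\begin{equation}\label{eq:paramfacts}
M\ge32,\qquad\gamma\le1,\qquad\alpha\le\theta^2,\qquad T=O\bigl(\kappa^{1/3}\delta^{-2/3}+\kappa^{1/2}\bigr).
\end{equation}
The process is driven by a function $h$, which will be a smooth approximation to $(f-\ell+\delta)/\theta$.

\begin{definition}[Admissible pair]
A pair $(h,\psi_0)$ is \emph{admissible} if the following hold. The function $h:\R^n\to\R$ is smooth and convex, with $\norm{\nabla h}\le1/\theta$ everywhere and $\min_{\bar B}h\le0$. The unit vector $\psi_0\in C_c^\infty(B)$ has $\norm{\nabla\psi_0}\le\kappa$, and $h\le53M$ on its support.
\end{definition}

A \emph{history} up to time $t\le T$ is a finite set $\omega=\{t_1<\dots<t_j\}\subset(0,t]$ of jump times. Let $\Omega_t$ be the set of histories. We give it the measure $d\omega$ that is Lebesgue measure on the histories of each size $j\ge1$ and has mass $1$ on the empty history. For $\omega\in\Omega_t$, define
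\[
s=53M-\gamma t+|\omega|,\qquad u(x)=e^{h(x)-s},\qquad z=(i+\gamma/2)u.
\]
Thus the level $s$ drifts down and goes up by one at each jump. It always satisfies $s\ge52M$.

\begin{definition}[The process]
The unnormalized state $\psi_{t,\omega}\in L^2(B)$ is obtained from $\psi_0$ as follows. Between jumps it evolves by
\begin{equation}\label{eq:evolve}
\partial_t\psi=-(iK+z)\psi.
\end{equation}
At each time in $\omega$ it is multiplied by $\sqrt{\gamma u}$, with $u$ evaluated just before the jump. We write $\Psi_t\in L^2(\Omega_t\times B)$ for the function $(\omega,x)\mapsto\psi_{t,\omega}(x)$.
\end{definition}

These states are regular enough for the calculations below. Since $h$ is smooth and $s\ge52M$, multiplication by $u$ and by $\sqrt u$ is bounded on $\cD$, uniformly in $t$ and $\omega$. Also $e^{-itK}$ is a strongly continuous group on $\cD$ that preserves the graph norm. So the Dyson series for \eqref{eq:evolve} converges in $\cD$. Between jumps, $\psi_{t,\omega}$ is continuous in $\cD$ and continuously differentiable in $L^2(B)$. Moreover $\norm{\psi_{t,\omega}}_{H^2}\le C^{|\omega|+1}$ for some finite $C$ depending on the pair and the parameters.

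The histories of size $j$ have total mass $t^j/j!$, so all integrals over $\Omega_t$ below converge absolutely. For each quantity $F(t,\omega)$ that we consider,
\begin{equation}\label{eq:master}
\frac d{dt}\int_{\Omega_t}F(t,\omega)\,d\omega=\int_{\Omega_t}\Bigl(\partial_tF(t,\omega)+F(t,\omega\cup\{t\})\Bigr)d\omega.
\end{equation}
To see this, write $F(t,\omega)$ as its value just after the last jump plus the integral of $\partial_tF$ since then, and use Fubini's theorem. We call the two terms on the right the \emph{drift term} and the \emph{jump term}.

\begin{lemma}[Overlaps]\label{lem:overlap}
For two admissible pairs, with primes marking the second,
\[
\frac d{dt}\ip{\Psi_t}{\Psi'_t}=\int_{\Omega_t}\bigl\langle\psi_{t,\omega},\,(\gamma\sqrt{uu'}-\bar z-z')\,\psi'_{t,\omega}\bigr\rangle\,d\omega.
\]
In particular, $\norm{\Psi_t}=1$ for all $t$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:master} to $F=\ip\psi{\psi'}$. The contributions of $K$ cancel, so the drift term is $-\ip\psi{(\bar z+z')\psi'}$. The jump term is $\gamma\ip\psi{\sqrt{uu'}\psi'}$. When the two pairs are equal, the sum vanishes because $\bar z+z=\gamma u$.
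\end{proof}

So $|\Psi_t|^2$ is a probability density on pairs $(\omega,x)$. For an observable $X$, which may depend on $t$ and $\omega$, we write $\langle X\rangle=\ip{\psi_{t,\omega}}{X\psi_{t,\omega}}$ and $\E_t[X]=\int_{\Omega_t}\langle X\rangle\,d\omega$. The same calculation with $F=|\omega|\,\norm\psi^2$ gives
\begin{equation}\label{eq:jumps}
\frac d{dt}\E_t[\,|\omega|\,]=\gamma\,\E_t[u].
\end{equation}

\subsection{The process descends}

The next lemma is the reason for the jumps. It bounds the energy, and with it the quantity that will determine the query cost.

\begin{lemma}[Energy bound]\label{lem:energy}
For every admissible pair, $\E_t[K+u]\le3M$ for all $t\le T$, and
\[
\int_0^T\E_t[u^2]\,dt\le15T.
\]
\end{lemma}

\begin{proof}
Apply \eqref{eq:master} to $F=\langle K+u\rangle$. Between jumps $\partial_tu=\gamma u$, so the drift term is
\[
\gamma\langle u\rangle+2\re\bigl\langle(K+u)\psi,\,-i(K+u)\psi-\tfrac\gamma2u\psi\bigr\rangle
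=\gamma\langle u\rangle-\gamma\re\ip{K\psi}{u\psi}-\gamma\langle u^2\rangle.
\]
A jump replaces $u$ by $u/e$, so the jump term is
\[
\gamma\alpha\norm{\nabla(\sqrt u\,\psi)}^2+\gamma e^{-1}\langle u^2\rangle.
\]
The product rule and an integration by parts give
\[
\alpha\norm{\nabla(\sqrt u\,\psi)}^2=\re\ip{K\psi}{u\psi}+\alpha\bigl\langle|\nabla\sqrt u|^2\bigr\rangle.
\]
Since $\alpha\le\theta^2$, we have $\alpha|\nabla\sqrt u|^2=\alpha u|\nabla h|^2/4\le u/4$ pointwise. Adding the two terms,
\[
\frac d{dt}\E_t[K+u]\le\gamma\,\E_t\Bigl[\tfrac54u-(1-e^{-1})u^2\Bigr]\le\gamma\Bigl(1-\tfrac15\E_t[u^2]\Bigr).
\]
The last step holds because $(\frac45-e^{-1})u^2-\frac54u+1$ has negative discriminant.

Initially $\E_0[K]\le\alpha\kappa^2=M$ and $\E_0[u]\le1$. Since $\gamma T=M$, integration gives
\[
\E_t[K+u]+\frac\gamma5\int_0^t\E_{t'}[u^2]\,dt'\le2M+1\le3M.
\]
Both claims follow, as $K$ and $u$ are nonnegative.
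\end{proof}

We now use convexity to show that jumps undo only a fraction of the downward drift.

\begin{lemma}[Few jumps]\label{lem:virial}
For every admissible pair, $\E_T[\,|\omega|\,]\le M/4$.
\end{lemma}

\begin{proof}
Choose $x^*\in\bar B$ with $h(x^*)\le0$, and let $Y$ and $D$ be as in \eqref{eq:rellich}. The operator $A=-iD$ is symmetric on $H^1_0(B)$, and
\[
\langle A\rangle=\im\int_B\bar\psi\;Y\cdot\nabla\psi.
\]
Apply \eqref{eq:master} to $F=\langle A\rangle$. The drift term is $2\re\ip{A\psi}{\partial_t\psi}$, which by \eqref{eq:evolve} has three parts. The kinetic part is
\[
2\re\ip{A\psi}{-iK\psi}=-2\alpha\re\ip{D\psi}{\Delta\psi}\le2\langle K\rangle,
\]
by \eqref{eq:rellich}. The potential part is
\[
2\re\ip{A\psi}{-iu\psi}=\int_Bu\,\bigl(Y\cdot\nabla|\psi|^2+n|\psi|^2\bigr)=-\langle u\,Y\cdot\nabla h\rangle\le-\langle uh\rangle,
\]
because convexity gives $Y\cdot\nabla h(x)\ge h(x)-h(x^*)\ge h(x)$. The damping part is
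\[
-\gamma\re\ip{A\psi}{u\psi}=-\gamma\im\int_Bu\,\bar\psi\;Y\cdot\nabla\psi.
\]
Since $\sqrt u$ is real, this cancels the jump term $\gamma\ip{\sqrt u\,\psi}{A\sqrt u\,\psi}$. Together with Lemma~\ref{lem:energy}, we obtain
\begin{equation}\label{eq:virial}
\frac d{dt}\E_t[A]\le2\E_t[K]-\E_t[uh]\le6M-\E_t[uh].
\end{equation}

As $|Y|\le2$, the Cauchy--Schwarz inequality gives $|\E_t[A]|\le2\sqrt{\E_t[K]/\alpha}$. This is at most $2\kappa$ at time $0$ and at most $2\sqrt3\,\kappa$ at time $T$. Integrating \eqref{eq:virial} and using $\kappa=MT$,
\[
\int_0^T\E_t[uh]\,dt\le6MT+6\kappa=12MT.
\]
On the other hand, $uh=us+u\log u\ge52Mu-1$ pointwise. Therefore $52M\int_0^T\E_t[u]\,dt\le13MT$. By \eqref{eq:jumps}, $\E_T[\,|\omega|\,]\le\gamma T/4=M/4$.
\end{proof}

\begin{lemma}[Progress]\label{lem:progress}
For every admissible pair, measuring the position in $\Psi_T$ yields a point with $h(x)\le53M-M/4$ with probability at least $2/5$.
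\end{lemma}

\begin{proof}
By Markov's inequality and the last two lemmas, $\Pr(|\omega|>M/2)\le1/2$ and $\Pr(u>30M)\le1/10$. If neither event occurs, then
\[
h(x)=s+\log u\le52M+M/2+\log(30M).
\]
Finally, $\log(30M)\le M/4$ for $M\ge32$.
\end{proof}

\subsection{Simulating the process with queries}

The potential $u$ can be enormous in parts of the ball, but we only need to pay for it where the particle is.

Let $\cW$ be the space of square-integrable $\mathbb C^2$-valued functions of $(t,\omega,x)$, where $t\in[0,T]$, $\omega\in\Omega_t$, and $x\in B$. For any bounded measurable $h$ on $B$, let $O_h$ act on $\cW$ by multiplying the value at $(t,\omega,x)$ by the matrix
\begin{equation}\label{eq:cayley}
\begin{pmatrix}p&-\bar q\\ q&\bar p\end{pmatrix},\qquad p=\frac{1-z}{1+z},\qquad q=\frac{\sqrt{2\gamma u}}{1+z}.
\end{equation}
This matrix is unitary because $2\gamma u=4\re z$. It depends on $h$ only through the single value $h(x)$.

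As functions of $h(x)$, the entries have derivatives $-2z/(1+z)^2$ and $pq/2$. Since $\re z\ge0$, both have modulus at most $1$. Hence for any two functions $h$ and $\hat h$,
\begin{equation}\label{eq:stable}
\norm{O_h-O_{\hat h}}\le2\sup_B|h-\hat h|.
\end{equation}

\begin{lemma}[Simulation]\label{lem:sim}
There is an algorithm that makes $N=O(T)$ controlled calls to $O_h$ and, for every admissible pair $(h,\psi_0)$, maps $\psi_0$ to within distance $1/100$ of $\Psi_T$ tensored with a fixed state.
\end{lemma}

\begin{proof}
For each admissible pair define $v\in\cW$ by
\[
v(t,\omega,x)=\frac{\psi_{t,\omega}(x)}{\sqrt2}\begin{pmatrix}1+z\\0\end{pmatrix},
\qquad\text{so that}\qquad
(O_hv)(t,\omega,x)=\frac{\psi_{t,\omega}(x)}{\sqrt2}\begin{pmatrix}1-z\\\sqrt{2\gamma u}\end{pmatrix}.
\]
For two pairs, we have the pointwise identity
\[
\tfrac12(1-\bar z)(1-z')+\gamma\sqrt{uu'}-\tfrac12(1+\bar z)(1+z')=\gamma\sqrt{uu'}-\bar z-z'.
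\]
Integrating Lemma~\ref{lem:overlap} over $[0,T]$ therefore gives
\[
\ip{\Psi_T}{\Psi'_T}-\ip{\psi_0}{\psi'_0}=\ip{O_hv}{O_{h'}v'}-\ip v{v'},
\]
which is \eqref{eq:gram}. Since $\gamma\le1$, we have $|1+z|^2\le2+\frac32u^2$. By Lemma~\ref{lem:energy},
\[
\norm v^2\le\int_0^T\Bigl(1+\tfrac34\E_t[u^2]\Bigr)dt\le13T.
\]
Now apply Lemma~\ref{lem:catalyst} with $N=\lceil520000\,T\rceil$.
\end{proof}

It remains to pass from smooth functions to the actual finite-precision oracle.

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Let $\eta=\theta/(600N)$. Partition $B$ into finitely many measurable cells of diameter at most $\eta$, each with a representative in $B$ that can be queried. Let $\hat f(x)$ be the oracle's answer, accurate to $\eta$, at the representative of the cell of $x$. Put $\hat h=(\hat f-\ell+\delta)/\theta$.

A controlled call to $O_{\hat h}$ takes two queries: compute $\hat f(x)$, apply the matrix \eqref{eq:cayley}, and uncompute. Our algorithm runs Lemma~\ref{lem:sim} on the input $\varphi$ with the oracle $O_{\hat h}$. It then measures the cell containing the position and outputs its representative. If the state is found outside the output space, it outputs $0$. This takes $2N=O(T)$ queries, which is the claimed number by \eqref{eq:paramfacts}.

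For the analysis, take a smooth convex $1$-Lipschitz function $\tilde f$ on $\R^n$ with
\begin{equation}\label{eq:smooth}
f-\eta\le\tilde f\le f\quad\text{on }\bar B.
\end{equation}
To construct it, extend $f|_{\bar B}$ by $x\mapsto\min_{y\in\bar B}(f(y)+\norm{x-y})$, convolve with a symmetric mollifier of radius $\eta$, and subtract $\eta$. Put $h=(\tilde f-\ell+\delta)/\theta$. Since $\delta/\theta=53M$, the pair $(h,\psi_0)$ is admissible.

We have $|h-\hat h|\le3\eta/\theta$ on $B$. By \eqref{eq:stable}, replacing $O_h$ by $O_{\hat h}$ in all $N$ calls moves the final state by at most $1/100$. Replacing $\psi_0$ by $\varphi$ moves it by at most another $1/100$. So the final state is within $3/100$ of the ideal one.

By Lemma~\ref{lem:progress}, with probability at least $2/5-6/100>1/4$ the position satisfies $\tilde f\le\ell-\theta M/4=\ell-\delta/212$. The representative of its cell then has $f\le\ell-\delta/212+2\eta\le\ell-\delta/250$.
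\end{proof}

\subsection{Upper bounds}

Fix a real even function $\chi\in C_c^\infty(-1,1)$ with $\norm\chi_{L^2}=1$. For $y\in\R^n$ and $r>0$, define the wave packet
\[
\varphi_{y,r}(x)=\prod_{j=1}^n\Bigl(\frac{\sqrt n}r\Bigr)^{1/2}\chi\Bigl(\frac{\sqrt n\,(x_j-y_j)}r\Bigr).
\]
It is a unit vector supported in the open ball of radius $r$ around $y$, and $\norm{\nabla\varphi_{y,r}}=\norm{\chi'}_{L^2}\,n/r$.

We can now prove the main theorem.

\UB*

\begin{proof}
If $n>\eps^{-3}$, subgradient descent already uses only $O(\eps^{-2})=O(n^{1/3}/\eps)$ queries. So assume $n\le\eps^{-3}$.

Let $\delta_j=(1-1/2000)^j$, and let $J$ be the first index with $\delta_J\le\eps$. We construct points $x_j\in B$ with $f(x_j)-f^*\le\delta_j$, starting from $x_0=0$. Given $x_j$, put $r=\delta_j/2000$ and apply Proposition~\ref{prop:step} with
\[
\varphi=\varphi_{(1-r)x_j,\,r},\qquad\ell=f(x_j)+2r,\qquad\delta=\delta_j/2,\qquad\kappa=Cn/\delta_j,
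\]
where $C$ is a large absolute constant. Run it $8(J-j)$ times, and let $x_{j+1}$ be the best point among the outputs and $x_j$.

If $f(x_j)-f^*\le\delta_j/2$, then $x_{j+1}$ is good enough whatever the outputs are. Otherwise $f^*\le\ell-\delta$. The packet $\varphi$ is supported in $B$ and within distance $2r$ of $x_j$, so the hypotheses hold with $\psi_0=\varphi$. Each run then succeeds with probability at least $1/4$, and a successful run outputs a point of value at most
\[
\ell-\delta_j/500=f(x_j)-\delta_j/1000.
\]
This is twice the required decrease, which leaves room for rounding when we set $\ell$ and compare values. The probability that some stage fails is at most $\sum_{m\ge1}(3/4)^{8m}<1/3$.

One run in stage $j$ costs $O(n^{1/3}/\delta_j+\sqrt{n/\delta_j})$ queries. This decays geometrically in $J-j$, while the number of runs grows linearly. So the total is $O(n^{1/3}/\eps+\sqrt{n/\eps})$, and the first term dominates when $n\le\eps^{-3}$.
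\end{proof}

For a maximum of few affine functions, a much wider packet nearly fits in the sublevel set. This reduces $\kappa$ from $n/\eps$ to $n$.

\POLY*

\begin{proof}
We keep the best point $x$ found so far, starting from $0$. Suppose that $f(x)-f^*>\eps$. Let $r>0$ be a small constant depending on $C_0$. Put $y=(1-r)x$, $\varphi=\varphi_{y,r}$, $\ell=f(x)+\eps/500$, and $\delta=\eps$. By convexity,
\[
f(y)\le f(x)+r\bigl(f(0)-f(x)\bigr)\le f(x)+\eps/2000.
\]

Under the density $|\varphi|^2$, the displacement $\xi$ from $y$ has independent symmetric coordinates bounded by $r/\sqrt n$. Hoeffding's inequality and a union bound give
\[
\Pr\Bigl(\max_i\ip{a_i}\xi>\frac\eps{2000}\Bigr)\le k\exp\Bigl(-\frac{n\eps^2}{8\cdot10^6\,r^2}\Bigr)\le\frac1{40000},
\]
where we used $n\eps^2\ge\log(2k)$ and took $r$ small enough. Outside this event, $f(y+\xi)\le f(x)+\eps/1000$.

Let $\zeta:\R^n\to[0,1]$ be smooth, with $|\nabla\zeta|=O(1/\eps)$, such that on $\bar B$ it equals $1$ where $f\le f(x)+\eps/1000$ and is supported where $f\le\ell$. We can take $\zeta$ to be a cutoff function applied to the approximation \eqref{eq:smooth} with $\eta=\eps/4000$. Then $\psi_0=\zeta\varphi/\norm{\zeta\varphi}$ is within $1/100$ of $\varphi$, and $\norm{\nabla\psi_0}=O(n+1/\eps)=O(n)$. The algorithm does not need to know $\zeta$.

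So Proposition~\ref{prop:step} applies with $\kappa=Cn$ for a large constant $C$. With probability at least $1/4$, one run lowers the best value by $\eps/500$. Since $f(0)-f^*\le C_0\eps$, a constant number of runs suffices. Each costs $O(n^{1/3}\eps^{-2/3}+\sqrt n)$ queries, and the first term dominates when $n\le\eps^{-4}$.
\end{proof}

\section{Quantum lower bound}\label{sec:lb}

This section proves the following theorem.

\LB*

The argument of~\cite{GKNS21} ensures that, except with tiny probability, a query reveals at most one new hidden vector. This is the source of the logarithmic factors. We allow a query to reveal more than $j$ new vectors with probability exponentially small in $j$. For this we need a wall that exposes the hidden vectors only in order.

\subsection{Function family and basic properties}

Let $k=\lfloor1/(16\eps^2)\rfloor$, and let $n\ge C_1k^2$ for a large absolute constant $C_1$. Let $V=(v_1,\dots,v_k)$ be a uniformly random tuple of orthonormal vectors in $\R^n$.

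\begin{definition}[Hard function family]
For $1\le\tau\le k$, define
\begin{align*}
p_\tau(x)&=\max_{i\le\tau}\Bigl\{\ip{v_i}x-\frac i{2k^{3/2}}\Bigr\},\\
w_\tau(x)&=\min_{c_1\ge\dots\ge c_\tau\ge0}\Biggl\{\sqrt{\frac1k+\Bigl\|x+\sum_{i\le\tau}c_iv_i\Bigr\|^2}+\frac1k\sum_{i\le\tau}c_i\Biggr\}-\frac3{\sqrt k},
\end{align*}
and $f_V^{(\tau)}=\max\{p_\tau,w_\tau\}$. The hard function is $f_V=f_V^{(k)}$.
\end{definition}

The expression minimized in $w_\tau$ is jointly convex in $(x,c)$ and $1$-Lipschitz in $x$. Hence $w_\tau$ and $f_V^{(\tau)}$ are convex and $1$-Lipschitz on $\R^n$. The expression is also strictly convex and coercive in $c$, so its minimizer $c$ is unique. For this minimizer, put
\[
r=x+\sum_ic_iv_i,\qquad L=\sqrt{1/k+\norm r^2}.
\]
By joint convexity and the optimality of $c$, the vector $r/L$ is a subgradient of $w_\tau$ at $x$.

The oracle $O_V^{(\tau)}$ returns the value $f_V^{(\tau)}(x)$ together with a subgradient. The subgradient is $r/L$ if $w_\tau(x)\ge p_\tau(x)$. Otherwise it is $v_i$, for the smallest index $i$ that attains the maximum in $p_\tau(x)$. This oracle depends only on $v_1,\dots,v_\tau$. The algorithm is given $O_V=O_V^{(k)}$ and may query it anywhere in $\R^n$.

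\begin{lemma}[Approximate minima]\label{lem:min}
If $f_V(x)\le f_V^*+\eps$, then $\ip{v_k}x\le-1/(4\sqrt k)$.
\end{lemma}

\begin{proof}
At the unit vector $-\sum_iv_i/\sqrt k$ we have $p_k\le-1/\sqrt k$. Choosing every $c_i=1/\sqrt k$ shows that $w_k\le-1/\sqrt k$ there as well. Since $\eps\le1/(4\sqrt k)$, it follows that
\[
\ip{v_k}x-\frac1{2\sqrt k}\le f_V(x)\le-\frac3{4\sqrt k}.\qedhere
\]
\end{proof}

\subsection{Probabilistic facts about the function family}

\begin{lemma}[Queries rarely see far ahead]\label{lem:ahead}
Let $t\ge0$ and $j\ge1$ with $t+j\le k$. Fix $v_1,\dots,v_t$ and $x\in\R^n$. The probability over $v_{t+1},\dots,v_k$ that $O_V$ and $O_V^{(t+j)}$ answer differently at $x$ is at most $16^{-j}$.
\end{lemma}

\begin{proof}
Write the component of $x$ orthogonal to $v_1,\dots,v_t$ as $\rho e$, where $\rho\ge0$ and $e$ is a unit vector orthogonal to $v_1,\dots,v_t$. For $i>t$ put $\xi_i=\ip{v_i}e$, so that $\ip{v_i}x=\rho\xi_i$. Consider three events, in which $d$ ranges over $j<d\le k-t$:
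\begin{itemize}
\item[(a)] $|\xi_i|\le1/(4\sqrt k)$ for all $i>t$;
\item[(b)] $\xi_{t+1}+\dots+\xi_{t+d}>-d/(2k)$ for all $d$;
\item[(c)] $\xi_{t+d}-\xi_{t+1}<(d-1)/(24k)$ for all $d$.
\end{itemize}
Any fixed unit-norm linear combination of $v_{t+1},\dots,v_k$ is a uniformly random unit vector in a space of dimension $n-t\ge n/2$. By \eqref{eq:sphere}, the probability that one of the three events fails is at most
\[
2ke^{-C_1k/64}+\sum_{d>j}\Bigl(2e^{-C_1d/16}+2e^{-C_1(d-1)^2/4608}\Bigr).
\]
As $j\le k$, this is at most $16^{-j}$ when $C_1$ is large. We show that the answers agree when all three events hold.

First consider the wall. Let $c$, $r$, and $L$ correspond to $w_k(x)$. By (a), the component of $x$ orthogonal to all of $V$ has norm at least $\rho/2$. Hence
\begin{equation}\label{eq:wall}
L\ge\rho/2\qquad\text{and}\qquad w_k(x)\ge\rho/2-3/\sqrt k.
\end{equation}
Suppose that the last nonzero coefficient is $c_{t+d}$ with $d>j$. Decreasing $c_{t+1},\dots,c_{t+d}$ by the same small amount preserves the constraints. So optimality requires
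\[
0\ge\sum_{i=t+1}^{t+d}\Bigl(\frac{\ip r{v_i}}L+\frac1k\Bigr)\ge\frac\rho L\sum_{i=t+1}^{t+d}\xi_i+\frac dk,
\]
where we used $\ip r{v_i}=\rho\xi_i+c_i\ge\rho\xi_i$. Since $0\le\rho/L\le2$, this contradicts (b). Thus $c_i=0$ for all $i>t+j$, and $w_k$ and $w_{t+j}$ have the same value and the same vector $r/L$ at $x$.

If $w_k(x)\ge p_k(x)$, then also $w_{t+j}(x)\ge p_{t+j}(x)$, and the answers agree. Otherwise, they agree unless the smallest maximizing index in $p_k(x)$ is $t+d$ for some $d>j$. In that case (a) and \eqref{eq:wall} give
\[
\rho/4\ge\rho\xi_{t+d}\ge p_k(x)>w_k(x)\ge\rho/2-3/\sqrt k,
\]
so $\rho\le12/\sqrt k$. Comparing the indices $t+d$ and $t+1$ gives $\rho(\xi_{t+d}-\xi_{t+1})\ge(d-1)/(2k^{3/2})$. These two inequalities contradict (c).
\end{proof}

\subsection{Lower bound}

View the state of an algorithm as a vector-valued function $\psi$ of $V$, with norm $\norm\psi^2=\E_V\norm{\psi(V)}^2$. Let $\Pi_t$ be conditional expectation given $v_1,\dots,v_t$. This is the orthogonal projector onto states that depend only on these vectors. Put $P_0=\Pi_0$ and $P_t=\Pi_t-\Pi_{t-1}$ for $t\ge1$. We measure progress by the norm
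\[
\Phi(\psi)=\sum_{t=0}^k2^t\norm{P_t\psi}.
\]
The initial state has $\Phi=1$. Unitaries that do not depend on $V$ commute with every $P_t$, so they preserve $\Phi$.

\begin{lemma}[Progress per query]\label{lem:query}
For every $\psi$, we have $\Phi(O_V\psi)\le8\Phi(\psi)$.
\end{lemma}

\begin{proof}
By the triangle inequality we may assume that $\psi=P_t\psi$ for some $t$. Let $j\ge1$ with $t+j<k$. The state $O_V^{(t+j)}\psi$ depends only on $v_1,\dots,v_{t+j}$, so $P_{t+j+1}$ annihilates it.

Both oracles are block diagonal in the query point $x$. Their blocks differ by at most $2$ in norm, and are equal when the answers at $x$ agree. Condition on $v_1,\dots,v_t$, which determine $\psi$, and apply Lemma~\ref{lem:ahead} to each $x$. This gives
\[
\norm{P_{t+j+1}O_V\psi}\le\bigl\|(O_V-O_V^{(t+j)})\psi\bigr\|\le2\cdot4^{-j}\norm\psi.
\]
Therefore
\[
\Phi(O_V\psi)\le\Bigl(\sum_{\tau\le t+1}2^\tau+\sum_{j\ge1}2^{t+j+1}\cdot2\cdot4^{-j}\Bigr)\norm\psi\le8\cdot2^t\norm\psi.\qedhere
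\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
Let $\psi$ be the final state of an algorithm that makes at most $k/4$ queries. By Lemma~\ref{lem:query},
\[
\norm{\psi-\Pi_{k-1}\psi}=\norm{P_k\psi}\le2^{-k}\,8^{k/4}=2^{-k/4}.
\]
Let $\Gamma$ project onto the outputs $x\in\bar B$ with $\ip{v_k}x\le-1/(4\sqrt k)$. By Lemma~\ref{lem:min}, the success probability is at most $\norm{\Gamma\psi}^2$.

The state $\Pi_{k-1}\psi$ does not depend on $v_k$. So \eqref{eq:sphere} gives $\norm{\Gamma\Pi_{k-1}\psi}^2\le2e^{-C_1k/64}$. Hence the success probability is at most
\[
\bigl(2^{-k/4}+\sqrt2\,e^{-C_1k/128}\bigr)^2=2^{-\Omega(k)}.
\]
Since $k=\Theta(\eps^{-2})$, the theorem follows.
\end{proof}

\section{Open problems}\label{sec:open}

Gradient descent is optimal among quantum algorithms from dimension $O(\eps^{-4})$ onward, and it is not optimal in dimension $o(\eps^{-3})$. Several questions remain.

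\begin{enumerate}
\item Where between $\eps^{-3}$ and $\eps^{-4}$ does $n_*(\eps)$ lie? Lower bound arguments that also apply to parallel classical algorithms cannot lower the exponent $4$, because of the parallel algorithm of~\cite{BJLLS19}.
\item What is the complexity at $\eps=n^{-1/2}$? We know that it lies between $\Omega(n^{1/2})$ and $O(n^{5/6})$.
\item What is the largest $\eps$ for which $Q(n,\eps)=\widetilde\Omega(n)$? Theorem~\ref{thm:ub} shows that it is $\tO(n^{-2/3})$.
\item Can the descent step be implemented with few gates as well as few queries? The gate-efficient Lindbladian simulation of~\cite{CGWZ26b} is a natural starting point.
\end{enumerate}

\end{document}
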